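\documentclass[a4paper,12pt]{amsart}

\title[The generic orbit equivalence relation of a free group]{The generic orbit equivalence relation\\ of a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\swapnumbers
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\def\mbZ{\mathbb{Z}}
\def\mbF{\mathbb{F}}
\def\mcP{\mathcal{P}}
\def\mcR{\mathcal{R}}
\def\wFk{\widehat{\mbF}_k}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gen}{Gen}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\SL}{SL}

\newcommand{\inv}{^{-1}}
\newcommand{\actson}{\curvearrowright}

\theoremstyle{plain}
\newtheorem{fact}{Fact}[section]
\newtheorem{theorem}[fact]{Theorem}
\newtheorem{lem}[fact]{Lemma}
\newtheorem{prop}[fact]{Proposition}
\newtheorem{cor}[fact]{Corollary}
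\theoremstyle{definition}
\newtheorem{rem}[fact]{Remark}
\newtheorem{defin}[fact]{Definition}
\newtheorem{question}[fact]{Question}
\newtheorem{example}[fact]{Example}

\begin{document}

\begin{abstract}
We prove that a generic $k$-tuple of measure-preserving transformations is orbit equivalent to the action of the free group $\mbF_k$ on its profinite completion. This orbit equivalence class consists exactly of the ergodic actions that are existentially closed and weakly compact in the sense of Ozawa and Popa. Without ergodicity, the same two properties characterize the metrically generic actions, which gives a Rokhlin lemma for free groups.

More generally, the ergodic treeable equivalence relations with these two properties are classified by their cost, and every infinite strongly treeable group has a comeager orbit equivalence class. Weak compactness cannot be dropped: every non-amenable group has continuum many existentially closed actions, no two of them approximately isomorphic. This answers a question of Berenstein, Henson and Ibarluc\'ia.
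\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Two uniqueness theorems govern the aperiodic measure-preserving transformations of a standard probability space $(X,\mu)$. By Rokhlin's lemma, any two of them are \emph{approximately isomorphic}: one becomes conjugate to the other after a change on a set of arbitrarily small measure. By Dye's theorem \cite{Dye}, any two ergodic ones are \emph{orbit equivalent}: one has the same orbits as a conjugate of the other. Ornstein and Weiss \cite{OW} extended this theory to free probability measure-preserving (\emph{pmp}) actions of amenable groups.

For non-amenable groups, the theory is known mostly for its abundance of examples. A non-abelian free group has continuum many free ergodic actions that are pairwise not orbit equivalent (Gaboriau--Popa \cite{GP}). The same holds for every non-amenable group (Ioana \cite{Io11}, Epstein \cite{Ep}), and these actions cannot be classified by countable structures \cite{IKT}. For free groups, moreover, the orbit equivalence class of every free action is dense in the space of actions (Bowen \cite{Bo}). Our main result is that Dye's theorem nevertheless holds generically. We write $\wFk$ for the profinite completion of $\mbF_k$, with its Haar measure and the action by left translations.

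\begin{theorem}[See Corollary \ref{c:comeager}]\label{t:intro-main}
Let $2\leq k<\omega$. The actions of $\mbF_k$ that are orbit equivalent to $\mbF_k\actson\wFk$ form a comeager subset of $\Aut(X,\mu)^k$.
\end{theorem}

Thus there is a single equivalence relation, and a single group measure space II$_1$ factor, generated by a generic pair of transformations. We know of no earlier example of a non-amenable group with a comeager orbit equivalence class.

The proof goes through an intrinsic description of this class, half of which comes from model theory. An action is \emph{existentially closed} (\emph{e.c.}) if the finite statistics of any extension can be reproduced approximately, over given parameters, inside the action itself. Berenstein, Henson and Ibarluc\'ia \cite{BHI} axiomatized the e.c.\ actions of $\mbF_k$, and Goldbring, Seward and Tucker-Drob \cite{GSTD} did so for all approximately treeable groups. It is also shown in \cite{BHI} that $\wFk$ is e.c., and even \emph{metrically generic} in the sense of \cite{BBM}, which means that the actions approximately isomorphic to it form a comeager set. For $\mbZ$, existential closedness is just aperiodicity. Accordingly, \cite[Question~1.6]{BHI} asks for a Rokhlin lemma for free groups: are any two separable e.c.\ actions of $\mbF_2$ approximately isomorphic?

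One more hypothesis turns out to be needed, and it is one that Ozawa and Popa \cite{OP} introduced in order to prove uniqueness of Cartan subalgebras. An action on $X$ is \emph{weakly compact} if there are almost invariant, absolutely continuous self-couplings of $\mu$ that concentrate near the diagonal of $X\times X$ (Definition~\ref{d:wc}).

\begin{theorem}[See Theorems \ref{t:rokhlin} and \ref{t:dye}]\label{t:intro-char}
Let $2\leq k<\omega$. An action of $\mbF_k$ is approximately isomorphic to $\wFk$ if and only if it is e.c.\ and weakly compact. It is orbit equivalent to $\wFk$ if and only if it is e.c., weakly compact and ergodic.

In the latter case, it can be made conjugate to $\wFk$ by changing the generators on a set of arbitrarily small measure, without changing the orbits.
\end{theorem}

Both properties make sense for pmp equivalence relations. We obtain from this a classification theorem that contains Dye's as the case of cost~$1$. Recall that a group is \emph{strongly treeable} if all of its free actions generate treeable relations. Amenable groups, free groups and, by \cite{CGMT}, surface groups are examples.

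\begin{theorem}[See Theorem \ref{t:classification} and Corollary \ref{c:treeable}]
For each $c\in[1,\infty]$ there is, up to isomorphism, exactly one ergodic, treeable, e.c.\ and weakly compact equivalence relation $\mcR_c$ of cost $c$. The generic action of any infinite strongly treeable group of cost $c$ generates a copy of $\mcR_c$.
\end{theorem}

For instance, the action of the genus $g$ surface group on its profinite completion is orbit equivalent to that of $\mbF_{2g-1}$ on its own (Corollary~\ref{c:surface}). This contrasts with the rigidity of profinite actions with spectral gap \cite{Io16}.

Finally, we show that the question from \cite{BHI}, as it stands, has a negative answer, and that the uniqueness it asks for characterizes amenability.

\begin{theorem}[See Theorem \ref{t:many}]
Every countable non-amenable group has continuum many separable e.c.\ actions, no two of which are approximately isomorphic or orbit equivalent. For $\mbF_k$, $2\leq k<\omega$, they can be taken ergodic.
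\end{theorem}

The proof of Theorem~\ref{t:intro-char} has two parts. In Section~\ref{s:rokhlin} we turn the couplings given by weak compactness into almost equivariant maps onto finite quotients of $\mbF_k$. These play the role of Rokhlin towers. In Section~\ref{s:dye} we show that, in any free ergodic action, such a map can be made exactly equivariant by a small change of the generators \emph{that preserves the orbits}. The changes are measurable Nielsen transformations. Moves of this kind appear in the work of Hjorth \cite{Hj06}, Bowen \cite{Bo} and Miller--Tserunyan \cite{MT}. What matters here is that the total size of the change is controlled independently of the finite quotient, so that the construction can be iterated. Section~\ref{s:treeable} deals with general treeable relations, and Section~\ref{s:many} with the non-generic e.c.\ actions.

Our method depends on treeability, and leaves open the following.

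\begin{question}
Is there a non-treeable group with a comeager orbit equivalence class? Is $\mbF_2\times\mbZ$ an example?
\end{question}

No knowledge of continuous logic is needed. For background on spaces of actions and on cost we refer to \cite{Ke} and \cite{KM}.

\noindent\hrulefill

\section{Two invariants of orbit equivalence}\label{s:invariants}

Throughout the paper, probability spaces are standard, maps and sets are measurable, actions are pmp, and null sets are ignored. We let $(X,\mu)$ be an atomless space and $\Gamma$ a countable group. The group $G=\Aut(X,\mu)$ and the space $A(\Gamma)\subseteq G^\Gamma$ of actions of $\Gamma$ carry the weak topology. We also use the complete \emph{uniform metric}
$$d(g,h)=\mu\{x:gx\neq hx\},$$
which is equivalent to the metric $\partial$ of \cite{BHI}. We extend it to finite tuples by summing over the coordinates. Two actions are approximately isomorphic if, on each finite subset of $\Gamma$, the first is a $d$-limit of conjugates of the second. We write $\|\nu-\nu'\|=\sup_E|\nu(E)-\nu'(E)|$ for the total variation distance, and $\mcP(x)$ for the atom of a partition $\mcP$ that contains $x$.

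By a \emph{relation} we mean a countable pmp equivalence relation $R$. Its full group is denoted by $[R]$, and its restriction to a non-null set $A$, with the normalized measure, by $R|_A$. The following is classical; see \cite{Ke,KM}.

\begin{fact}\label{f:basic}
\begin{enumerate}
\item The metric space $([R],d)$ is complete and separable.
\item Suppose $R$ is ergodic and $f,g$ are finite-valued functions with the same distribution on a set $D$. Then there is $u\in[R]$, supported on $D\cap\{f\neq g\}$, such that $g\circ u=f$ on $D$.
\item Let $H_n$ be the finite group of transformations of $[0,1)$ that permute the intervals $[j/n!,(j+1)/n!)$ by translations. The increasing union $\bigcup_nH_n$ is weakly dense in $\Aut([0,1))$.
\end{enumerate}
\end{fact}

It is convenient to phrase existential closedness as follows. Given $\Gamma\actson X$, a \emph{condition} consists of a finite partition $\mcP$ of $X$, a finite set $F\subseteq\Gamma$, a finite set $Q$, and an open set $O$ of probability measures on $\mcP\times Q^F$. It is \emph{satisfied} in an extension $\rho\colon Y\to X$ if there is $\xi\colon Y\to Q$ such that the law of
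\begin{equation}\label{eq:law}
y\mapsto\big(\mcP(\rho y),(\xi(\gamma y))_{\gamma\in F}\big)
\end{equation}
belongs to $O$.

\begin{defin}
An action $\Gamma\actson X$ is \emph{e.c.} if every condition that is satisfied in some extension is satisfied in $X$.
\end{defin}

It suffices to test countably many conditions, by taking $\mcP$ in a countable dense subalgebra and $O$ in a countable base. Every e.c.\ action is free, and every action has an e.c.\ extension, obtained as an inverse limit.

A \emph{coupling} of two probability measures is a measure on the product space having them as marginals. We let $G$ act diagonally on $X\times X$. The next definition is \cite[Def.~3.1]{OP}, with the positive unit vectors of $L^2(X\times X)$ used there replaced by their squares.

\begin{defin}\label{d:wc}
An action $\Gamma\actson X$ is \emph{weakly compact} if for every finite partition $\mcP$, every finite $F\subseteq\Gamma$ and every $\epsilon>0$ there is a coupling $\lambda\ll\mu\times\mu$ of $\mu$ with itself such that
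\begin{equation}\label{eq:wc}
\lambda\{(x,y):\mcP(x)\neq\mcP(y)\}<\epsilon\quad\text{and}\quad\|\gamma\lambda-\lambda\|<\epsilon\ \text{ for all }\gamma\in F.
\end{equation}
\end{defin}

It would be enough to ask that the marginals of $\lambda$ be close to $\mu$ in total variation. Indeed, one can then decrease the density of $\lambda$ until both marginals are at most $\mu$, and add the suitably normalized product of the two deficits.

An \emph{extension} of a relation $R$ on $X$ is a relation on a space $Y$, with a measure-preserving map $Y\to X$ that sends each class bijectively onto an $R$-class. Every element of $[R]$ lifts canonically to $Y$. Using these extensions, and $[R]$ in place of $\Gamma$, the two definitions above apply to relations. The part of the following lemma concerning weak compactness is essentially in \cite[\textsection 3]{OP}.

\begin{lem}\label{l:invariance}
Each of the two properties, existential closedness and weak compactness, satisfies the following.
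\begin{enumerate}
\item A free action has the property if and only if its orbit relation does.
\item If $R$ is ergodic and $\mu(A)>0$, then $R$ has the property if and only if $R|_A$ does.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By freeness, the extensions of the action and of its orbit relation $R$ are the same thing. Thus both properties pass from $R$ to the action. For the converse, let $t\in[R]$ and $\epsilon>0$. There are disjoint sets $A_1,\dots,A_m$, of total measure greater than $1-\epsilon$, such that $t$ agrees with some $\gamma_j\in\Gamma$ on $A_j$. The same then holds for the lift of $t$ to any extension. Hence a law as in (\ref{eq:law}) with $F\subseteq[R]$ is determined, up to an arbitrarily small error independent of $Y$ and $\xi$, by one that involves a finer partition and only elements of $\Gamma$. So if the action is e.c., then so is $R$.

Next, let $\lambda$ satisfy (\ref{eq:wc}) for the $\gamma_j$, for a partition measuring all $A_j$ and $tA_j$, and for a sufficiently small tolerance. Then $\lambda$ is within $2\epsilon$ of both $\sum_j\lambda|_{A_j\times A_j}$ and $\sum_j\lambda|_{tA_j\times tA_j}$. The image of the first sum under $t$ is $\sum_j(\gamma_j\lambda)|_{tA_j\times tA_j}$, which is within $\epsilon$ of the second. Thus $\|t\lambda-\lambda\|\leq5\epsilon$. This can be done for finitely many $t$ at once.

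(2) Choose a partition $X=X_1\sqcup\dots\sqcup X_m$ and $t_j\in[R]$ with $t_jX_j\subseteq A$, where $X_1=A$ and $t_1=1$. On $X_j\cap t\inv X_l$, an element $t\in[R]$ has the form $t_l\inv ut_j$ with $u\in[R|_A]$. Conversely, $[R|_A]$ is naturally a subgroup of $[R]$.

An extension $Y$ of $R$ restricts to an extension $Y_A$ of $R|_A$. Every extension of $R|_A$ arises in this way, as one sees by pulling it back along the map $X\to A$ that equals $t_j$ on $X_j$. A function $\xi$ on $Y$ is recovered from the tuple $\zeta=(\xi\circ t_j\inv)_j$ of functions on $Y_A$, since $\xi=\zeta_j\circ t_j$ over $X_j$. A function on $Y_A$ extends to $Y$ by a constant. Conditions therefore translate in both directions, which settles existential closedness.

For weak compactness, restrict a coupling on $X\times X$ to $A\times A$ and normalize. In the other direction, given a coupling $\lambda$ on $A\times A$, normalize $\sum_jt_j\inv(\lambda|_{t_jX_j\times t_jX_j})$. In both cases, if the original coupling satisfies (\ref{eq:wc}) for sufficiently large data and small tolerance, then the new measure has nearly the right marginals and concentrates near the diagonal. It is almost invariant by the computation in (1).
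\end{proof}

\noindent\hrulefill

\section{A Rokhlin lemma for free groups}\label{s:rokhlin}

In this section $k$ is finite, $s_1,\dots,s_k$ are free generators of $\mbF_k$, and an action of $\mbF_k$ is a tuple $\alpha=(a_1,\dots,a_k)\in G^k$.

Let $W$ be a finite $\mbF_k$-set. A map $\psi\colon X\to W$ is \emph{balanced} if all its fibers have measure $1/|W|$. Its \emph{defect} is
$$\delta(\psi)=\delta_\alpha(\psi)\coloneqq\sum_{i=1}^k\mu\{x:\psi(a_ix)\neq s_i\psi(x)\}.$$
We use the same notation for maps between finite $\mbF_k$-sets, with the uniform measure on the domain. More generally, a \emph{kernel} $p$ assigns to each $x\in X$ a probability measure $p_x$ on $W$, and its defect is
$$\delta(p)\coloneqq\sum_{i=1}^k\int\|p_{a_ix}-s_ip_x\|\,d\mu(x).$$
Changing a map on a set of measure $\epsilon$ changes its defect by at most $2k\epsilon$.

Existential closedness serves to replace kernels by maps.

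\begin{lem}\label{l:derandomize}
Suppose $\alpha$ is e.c. For every kernel $p$ into $W$, every finite partition $\mcP$ and every $\eta>0$, there is $\psi\colon X\to W$ such that $\delta(\psi)<\delta(p)+\eta$ and
$$\mu(P\cap\psi\inv(w))=\int_Pp_x(w)\,d\mu(x)\quad\text{for all }P\in\mcP,\ w\in W.$$
\end{lem}
\begin{proof}
Define $\xi\colon X\times[0,1)\to W$ by cutting the fiber over $x$ into consecutive intervals of lengths $p_x(w)$. For each $i$ and $x$, let $c_i(x)$ be an interval exchange that, for every $w$, sends as much as possible of the $w$-interval over $x$ into the $s_iw$-interval over $a_ix$. This can be done measurably in $x$, and then
$$\xi(a_ix,c_i(x)r)=s_i\xi(x,r)$$
except for a set of $r$ of measure $\|p_{a_ix}-s_ip_x\|$. Since $\mbF_k$ is free, the maps $(x,r)\mapsto(a_ix,c_i(x)r)$ define an extension of $\alpha$. In it, $\xi$ has defect $\delta(p)$ and has the required joint law with $\mcP$.

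As $\alpha$ is e.c., some $\psi\colon X\to W$ has these two properties up to an arbitrarily small error. Changing $\psi$ on a small set makes the joint law exact.
\end{proof}

\begin{lem}\label{l:lift}
Suppose $\alpha$ is e.c. Let $\pi\colon W\to V$ be an equivariant map of finite $\mbF_k$-sets whose fibers have equal size, and let $\varphi\colon X\to V$ be balanced. For every $\eta>0$ there is a balanced $\psi\colon X\to W$ with $\pi\psi=\varphi$ and $\delta(\psi)<\delta(\varphi)+\eta$.
\end{lem}
\begin{proof}
Let $p_x$ be the uniform measure on $\pi\inv(\varphi(x))$, so that $\delta(p)=\delta(\varphi)$. Apply Lemma~\ref{l:derandomize} with $\mcP$ the partition into fibers of $\varphi$.
\end{proof}

Weak compactness supplies the kernels. The point is that the almost invariance of an absolutely continuous coupling survives a \emph{weak} perturbation of the action on one of the two coordinates, and such a perturbation can make that action finite.

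\begin{lem}\label{l:finite}
Suppose $\alpha$ is e.c.\ and weakly compact. Let $\mcP$ be a finite partition whose atoms have rational measures, and let $\eta>0$. Then there are a finite $\mbF_k$-set $W$ and a balanced $\psi\colon X\to W$ with $\delta(\psi)<\eta$ whose fibers refine $\mcP$.
\end{lem}
\begin{proof}
Identify $X$ with $[0,1)$ so that the atoms of $\mcP$ are intervals with rational endpoints. Let $\epsilon=\eta/(2k+1)$. Choose a coupling $\lambda$, with density $f\in L^1(X\times X)$, such that $\lambda\{\mcP(x)\neq\mcP(y)\}<\epsilon$ and $\sum_i\|a_i\lambda-\lambda\|<\epsilon$. The action of $G\times G$ on $L^1(X\times X)$ is continuous. So, by Fact~\ref{f:basic}(3), there are $n$ and $b_1,\dots,b_k\in H_n$ with
$$\sum_i\|(a_i\times b_i)\lambda-\lambda\|<\epsilon.$$
Let $W$ be the set of intervals permuted by $H_n$, with $s_i$ acting as $b_i$. By increasing $n$ we may assume that each $w\in W$ lies in an atom $\mcP(w)$ of $\mcP$.

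Put $p_x(w)=\int_wf(x,y)\,d\mu(y)$. This kernel is the disintegration of the image $\bar\lambda$ of $\lambda$ in $X\times W$, and so
$$\delta(p)=\sum_i\|(a_i\times s_i)\bar\lambda-\bar\lambda\|<\epsilon.$$
Lemma~\ref{l:derandomize} gives a balanced $\psi_0\colon X\to W$ with $\delta(\psi_0)<\epsilon$ such that the set $D=\{x:\mcP(\psi_0(x))\neq\mcP(x)\}$ has measure less than $\epsilon$. The functions $\mcP(\psi_0(x))$ and $\mcP(x)$ have the same distribution. Hence there is $u\in G$, supported on $D$, with $\mcP(\psi_0(ux))=\mcP(x)$ for all $x$. Take $\psi=\psi_0\circ u$.
\end{proof}

We regard a finite quotient group of $\mbF_k$ as an $\mbF_k$-set under left translation. The following is the inductive step for both of our uniqueness theorems.

\begin{prop}\label{p:tower}
Suppose $\alpha$ is e.c.\ and weakly compact. Let $V$ be a finite quotient of $\mbF_k$ and let $\varphi\colon X\to V$ be balanced. Let $A\subseteq X$, let $N\trianglelefteq\mbF_k$ have finite index, and let $\eta>0$. Then there are a finite quotient $W=\mbF_k/N'$, with $N'\leq N\cap\ker(\mbF_k\to V)$, and a balanced $\psi\colon X\to W$ such that:
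\begin{enumerate}
\item $\varphi$ is the composition of $\psi$ with the quotient map $W\to V$;
\item $A$ differs from a union of fibers of $\psi$ by a set of measure less than $\eta$;
\item $\delta(\psi)<\delta(\varphi)+\eta$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\epsilon=\eta/5$. After changing $A$ by a set of measure less than $\eta$, we may assume that it meets each fiber of $\varphi$ in a set of rational measure. Lemma~\ref{l:finite} gives a balanced $\psi_1\colon X\to W_1$ with $\delta(\psi_1)<\epsilon$ such that $A$ is a union of fibers and $\varphi=\pi\psi_1$ for some $\pi\colon W_1\to V$. The fibers of $\pi$ have equal size, and $\delta(\pi)\leq\delta(\varphi)+\delta(\psi_1)$.

We first make $\pi$ equivariant. On the points $w$ satisfying $\pi(s_iw)=s_i\pi(w)$, the generator $s_i$ gives partial injections $\pi\inv(v)\to\pi\inv(s_iv)$, for $v\in V$. Extend them to bijections, and take the result as the new action of $s_i$ on $W_1$. This increases the defect of $\psi_1$ by at most $\delta(\pi)$, so now $\delta(\psi_1)<\delta(\varphi)+2\epsilon$.

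Next we make the finite action transitive. Let $m>1/\epsilon$ and $W_2=W_1\times\mbZ/m\mbZ$, where every generator adds $1$ to the second coordinate. By Lemma~\ref{l:lift}, $\psi_1$ lifts to a balanced $\psi_2\colon X\to W_2$ with $\delta(\psi_2)<\delta(\varphi)+3\epsilon$. The number $r$ of orbits in $W_2$ is at most $|W_2|/m$, and each orbit maps onto $V$. Pick points $w_1,\dots,w_r$ over the identity of $V$, one in each orbit, and precompose the action of $s_1$ with the cycle $(w_1\,\dots\,w_r)$. This merges the $s_1$-cycles through the $w_j$ into a single one and leaves the others unchanged. So the new action on $W_2$ is transitive. The map $W_2\to V$ is still equivariant, and $\delta(\psi_2)<\delta(\varphi)+4\epsilon$.

Finally, let $N'$ be the intersection of $N$ with the kernel of the action on $W_2$. Apply Lemma~\ref{l:lift} to the map $\mbF_k/N'\to W_2$, $gN'\mapsto gw_1$. Its composition with $W_2\to V$ is the quotient map, so the resulting $\psi$ is as required.
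\end{proof}

Fix a sequence $(A_n)_{n\geq1}$ in which each member of a countable dense subalgebra of the measure algebra appears infinitely often, and an enumeration $(N_n)_{n\geq1}$ of the finite index normal subgroups of $\mbF_k$. Call a sequence of balanced maps $\varphi_n\colon X\to V_n$ a \emph{complete tower} if $V_0$ is trivial and each $\varphi_n$ is related to $\varphi_{n-1}$ as in Proposition~\ref{p:tower}(1) and (2), for $A_n$, $N_n$ and some $\eta\leq1/n$. In that case $\varprojlim V_n=\wFk$, and the map
$$\theta=(\varphi_n)_n\colon X\to\wFk$$
is measure-preserving and generates the measure algebra of $X$. So $\theta$ is an isomorphism of probability spaces.

\begin{theorem}\label{t:rokhlin}
For $\alpha\in G^k$, the following are equivalent:
\begin{enumerate}
\item $\alpha$ is e.c.\ and weakly compact;
\item $\alpha$ is approximately isomorphic to $\wFk$;
\item $\alpha$ is metrically generic.
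\end{enumerate}
\end{theorem}
\begin{proof}
By \cite[Thms.~1.5 and 4.3]{BHI}, the action $\wFk$ is metrically generic, and every metrically generic action is e.c. Since any two comeager sets meet, (2) and (3) are equivalent.

$(2)\Rightarrow(1)$: Only weak compactness remains to be checked. Let $\beta$ be a conjugate of $\wFk$ with $d(\alpha,\beta)$ small. Given $\mcP$, there is a $\beta$-invariant finite partition, with atoms of equal measure, that refines $\mcP$ up to an arbitrarily small error. Let $\lambda$ be the normalized restriction of $\mu\times\mu$ to the pairs lying in a common atom. This coupling is $\beta$-invariant, and $\lambda\{\mcP(x)\neq\mcP(y)\}$ is small. Moreover, $\|a_i\lambda-\lambda\|=\|a_i\lambda-b_i\lambda\|\leq2d(a_i,b_i)$.

$(1)\Rightarrow(2)$: Let $0<\epsilon<1$. Applying Proposition~\ref{p:tower} with $\eta=2^{-n}\epsilon$ at step $n$, we get a complete tower with $\delta(\varphi_n)<\epsilon$ for all $n$. Put $b_i=\theta\inv s_i\theta$. The set $\{x:a_ix\neq b_ix\}$ is the increasing union of the sets $\{x:\varphi_n(a_ix)\neq s_i\varphi_n(x)\}$. Hence $d(\alpha,\beta)=\lim_n\delta(\varphi_n)\leq\epsilon$.
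\end{proof}

\noindent\hrulefill

\section{Changing generators within the orbits}\label{s:dye}

We now repeat the preceding construction while keeping the orbits fixed. By Fact~\ref{f:basic}(2), an ergodic subrelation allows any rearrangement we wish, so we begin with a way of producing ergodicity. Miller and Tserunyan \cite{MT} proved that every free ergodic action of $\mbF_k$ is orbit equivalent to one with ergodic generators. We need a version that uses only small perturbations.

\begin{lem}\label{l:ergodic}
Let $S$ be a relation on $X$ and let $t\in G$. Suppose that $tu$ is aperiodic for every $u\in[S]$. Then, for a $d$-dense set of $u\in[S]$, every $tu$-invariant set is $S$-invariant.
\end{lem}
\begin{proof}
Let $E_u$ be the orthogonal projection of $L^2(X)$ onto the $tu$-invariant functions. By the mean ergodic theorem, for each $f\in L^2(X)$ the map $u\mapsto E_uf$ is a pointwise limit of continuous maps on the Polish space $[S]$. Its points of continuity are therefore comeager. Using a countable dense set of functions, we get a comeager set of points at which all these maps are continuous. Let $u$ be such a point and put $t_0=tu$.

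Suppose that $B$ is $t_0$-invariant but not $S$-invariant. There are then $v\in[S]$ and a non-null $C\subseteq B$ with $vC\cap B=\emptyset$. Given $n$, join two points $x,y\in C$ by an edge if $y=t_0^jx$ or $vy=t_0^jvx$ for some $0<|j|<n$. This Borel graph has no loops and has degree less than $4n$, so it has a Borel coloring with $4n$ colors \cite{KST}. Let $C_n$ be a color class with $\mu(C_n)\geq\mu(C)/4n$. The sets $t_0^{-j}C_n$, for $0\leq j<n$, are disjoint. Thus $\mu(C_n)\leq1/n$, and their union $K_n\subseteq B$ has measure at least $\mu(C)/4$.

Let $v_n\in[S]$ be the involution that exchanges $x$ and $vx$ for $x\in C_n$ and fixes all other points, and put $t_n=t_0v_n$. For $x\in C_n$, the sequence
$$t_0^{-n+1}x,\ \dots,\ t_0\inv x,\ x,\ t_0vx,\ \dots,\ t_0^nvx$$
is a segment of a $t_n$-orbit. Its last $n$ points lie outside $B$, so $t_n^nK_n\cap B=\emptyset$. A $t_n$-invariant function $f$ has the same integral over $K_n$ and over $t_n^nK_n$, whence $\|f-1_B\|_1\geq\mu(K_n)\geq\mu(C)/4$. But $uv_n\to u$, so the $t_n$-invariant functions $E_{uv_n}1_B$ converge to $E_u1_B=1_B$. This is a contradiction.
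\end{proof}

For the rest of the section, $2\leq k<\omega$ and $R$ is the orbit relation of a free ergodic action of $\mbF_k$. Let
$$\Gen(R)\coloneqq\{\beta\in[R]^k:\beta\text{ generates }R\}.$$
For $t\in[R]$ and $\epsilon>0$, the set of $\beta\in[R]^k$ such that
\begin{equation}\label{eq:generation}
\mu\{x:tx\text{ is in the $\beta$-orbit of }x\}>1-\epsilon
\end{equation}
is $d$-open, because the inequality is witnessed by finitely many words. So $\Gen(R)$ is a $G_\delta$ subset of $[R]^k$, and the topology that $d$ induces on it is completely metrizable.

We use two results of Gaboriau \cite{Ga}: a free action of $\mbF_k$ has cost $k$, and a graphing that attains a finite cost is a treeing. Together they imply that \emph{every element of $\Gen(R)$ is a free action}. This does not require ergodicity.

We move within $\Gen(R)$ as follows.

\begin{lem}\label{l:nielsen}
Let $\alpha\in\Gen(R)$, $i\leq k$ and $D\subseteq X$. Let $S$ be the relation generated by the $a_j$ with $j\neq i$ together with the restriction of $a_i$ to $X\setminus D$.
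\begin{enumerate}
\item If $u\in[S]$ is supported on $D$, then replacing $a_i$ by $a_iu$ gives an element of $\Gen(R)$.
\item Suppose that $S$ is ergodic, that $\psi$ maps $X$ to a finite $\mbF_k$-set, and that $\psi$ and $s_i\inv\psi a_i$ have the same distribution on $D$. Then there is $u\in[S]$, supported on $D\cap\{\psi a_i\neq s_i\psi\}$, such that $\psi a_iu=s_i\psi$ on $D$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), the relation generated by the new tuple contains $S$. Its full group thus contains $u$, and hence $a_i$. Part (2) is Fact~\ref{f:basic}(2).
\end{proof}

We refer to the move in (2) as \emph{correcting $a_i$ on $D$}.

\begin{prop}\label{p:correction}
Let $\alpha\in\Gen(R)$, let $W$ be a finite transitive $\mbF_k$-set, and let $\psi\colon X\to W$ be balanced. For every $\eta>0$ there is $\beta\in\Gen(R)$ such that $\psi$ is $\beta$-equivariant and
$$d(\alpha,\beta)<\delta_\alpha(\psi)+\eta.$$
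\end{prop}
\begin{proof}
We modify the tuple finitely many times, always by Lemma~\ref{l:nielsen}, and keep calling it $(a_1,\dots,a_k)$. In both uses of Lemma~\ref{l:ergodic}, the aperiodicity hypothesis holds by Lemma~\ref{l:nielsen}(1) and the freeness of the elements of $\Gen(R)$.

\emph{Step 1.} Apply Lemma~\ref{l:ergodic} to $a_k$ and the relation generated by $a_1,\dots,a_{k-1}$. After changing $a_k$ on a set of measure less than $\eta/3$, every $a_k$-invariant set is invariant under all the generators. So $a_k$ is now ergodic. The defect of $\psi$ has grown by less than $\eta/3$.

\emph{Step 2.} Since $a_k$ is ergodic and $\psi$ is balanced, we can correct $a_1,\dots,a_{k-1}$, one after another, on all of $X$. Now $\psi a_i=s_i\psi$ for all $i<k$.

\emph{Step 3.} Let $S$ consist of the pairs of points that lie in the same $a_k$-orbit and in the same fiber of $\psi$. As $a_k$ is ergodic, the $S$-invariant sets are the unions of fibers. Apply Lemma~\ref{l:ergodic} to $a_1$ and $S$. After changing $a_1$ on a set of measure less than $\eta/3$, we still have $\psi a_1=s_1\psi$, and in addition
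\begin{equation}\label{eq:fibers}
\text{every $a_1$-invariant set has the form $\psi\inv(U)$ with $U\subseteq W$.}
\end{equation}

\emph{Step 4.} It remains to correct $a_k$. The other generators need not act ergodically, so we do this in two halves. Split each of the sets
$$X_{w,w'}=\{x:\psi(x)=w,\ \psi(a_kx)=w'\}$$
into two parts of equal measure. Let $D$ be the union of the first parts and $D'$ that of the second parts. On each of $D$ and $D'$, both $\psi$ and $s_k\inv\psi a_k$ are uniformly distributed.

The relation generated by $a_1,\dots,a_{k-1}$ and $a_k|_{D'}$ is ergodic. Indeed, by (\ref{eq:fibers}) an invariant set has the form $\psi\inv(U)$. If $X_{w,w'}$ is non-null then so is $X_{w,w'}\cap D'$, and hence $w\in U$ if and only if $w'\in U$. So the set is $a_k$-invariant, and therefore trivial. We can thus correct $a_k$ on $D$. This leaves $a_k|_{D'}$ unchanged.

After this, the relation generated by $a_1,\dots,a_{k-1}$ and $a_k|_D$ is ergodic too. Indeed, an invariant set is again of the form $\psi\inv(U)$. The set $U$ is invariant under $s_1,\dots,s_{k-1}$, and also under $s_k$ because $D$ meets every fiber in positive measure. By transitivity, $U$ is empty or all of $W$. So we can correct $a_k$ on $D'$.

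Let $\beta$ be the resulting tuple. The changes in Steps 2 and 4 add up to less than $\delta_\alpha(\psi)+\eta/3$, and those in Steps 1 and 3 to less than $2\eta/3$.
\end{proof}

\begin{theorem}\label{t:dye}
Let $2\leq k<\omega$. For $\alpha\in G^k$, the following are equivalent:
\begin{enumerate}
\item $\alpha$ is ergodic, e.c.\ and weakly compact;
\item $\alpha$ is orbit equivalent to $\wFk$;
\item for every $\epsilon>0$ there is a conjugate $\beta$ of $\wFk$ that has the same orbits as $\alpha$ and satisfies $d(\alpha,\beta)<\epsilon$.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (3) implies (2). If (2) holds then $\alpha$ is free, by Gaboriau's results, and (1) follows from Theorem~\ref{t:rokhlin} and Lemma~\ref{l:invariance}.

Assume (1), and let $R$ be the orbit relation of $\alpha$. By Lemma~\ref{l:invariance}, every element of $\Gen(R)$ is e.c.\ and weakly compact. Fix a complete compatible metric $d'\geq d$ on $\Gen(R)$. We construct $\alpha_n\in\Gen(R)$, with $\alpha_0=\alpha$, and a complete tower $(\varphi_n)$, such that
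$$\varphi_n\text{ is $\alpha_n$-equivariant}\quad\text{and}\quad d'(\alpha_{n-1},\alpha_n)<2^{-n}\epsilon.$$
Given $\alpha_{n-1}$ and $\varphi_{n-1}$, choose $0<\eta\leq1/n$ so small that, in $\Gen(R)$, the $d$-ball of radius $2\eta$ around $\alpha_{n-1}$ lies in the $d'$-ball of radius $2^{-n}\epsilon$. Proposition~\ref{p:tower}, applied to $\alpha_{n-1}$, gives the next map $\varphi_n$ of the tower, with $\delta_{\alpha_{n-1}}(\varphi_n)<\eta$. Proposition~\ref{p:correction} then gives $\alpha_n$.

The sequence $(\alpha_n)$ converges to some $\beta\in\Gen(R)$ with $d(\alpha,\beta)<\epsilon$. Each $\varphi_n$ is equivariant for all $\alpha_m$ with $m\geq n$, and hence for $\beta$. Thus $\theta=(\varphi_n)_n$ conjugates $\beta$ to $\wFk$.
\end{proof}

\begin{cor}\label{c:comeager}
The orbit equivalence class of $\wFk$ consists exactly of the ergodic, metrically generic actions. In particular, it is comeager in $G^k$.
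\end{cor}
\begin{proof}
Combine Theorems~\ref{t:rokhlin} and \ref{t:dye}. The metrically generic actions are comeager, and so are those whose first generator is ergodic.
\end{proof}

\noindent\hrulefill

\section{Treeable relations and groups}\label{s:treeable}

In this section we extend Theorem~\ref{t:dye} to all costs. We rely on the following results.

\begin{fact}\label{f:cost}
Let $R$ be an ergodic relation on $X$ and let $\mu(A)>0$.
\begin{enumerate}
\item \textup{(\cite{Ga})} $R$ is treeable if and only if $R|_A$ is, and $\cost(R)-1=\mu(A)(\cost(R|_A)-1)$. If $R$ is treeable of cost $1$, it is hyperfinite.
\item \textup{(\cite{Hj06})} If $R$ is treeable and its cost $k$ is an integer or $\infty$, then $R$ is generated by a free action of $\mbF_k$.
\item \textup{(\cite{Ga})} All free actions of a strongly treeable group have the same cost.
\end{enumerate}
\end{fact}

We first show that our hypotheses hold generically. We use the theorem of Elek and Lippner \cite{EL} that treeable relations are sofic, in the following form. If $\Gamma\actson X$ is free and treeable and $\mcP$ is a finite partition, there are finite sets $V_n$ and maps $\sigma_n\colon\Gamma\to\Sym(V_n)$ and $\xi_n\colon V_n\to\mcP$ such that, for all $\gamma,\gamma'\in\Gamma$:
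\begin{itemize}
\item $d(\sigma_n(\gamma\gamma'),\sigma_n(\gamma)\sigma_n(\gamma'))\to0$;
\item the law of $(\xi_n(v),\xi_n(\sigma_n(\gamma)v))$ tends to that of $(\mcP(x),\mcP(\gamma x))$.
\end{itemize}
Here $V_n$ has the uniform measure. Finite extensions defined along a treeing, as in the next proof, are also used in \cite{GSTD}.

\begin{prop}\label{p:generic}
If $\Gamma$ is infinite and strongly treeable, the ergodic, e.c.\ and weakly compact actions are comeager in $A(\Gamma)$.
\end{prop}
\begin{proof}
An infinite treeable group does not have property (T) \cite{AS}, so its ergodic actions are comeager \cite[\textsection 12]{Ke}.

For a fixed condition, the set $U$ of actions on $X$ that satisfy it is open. Suppose it is satisfied in an extension $Y$ of $\alpha$. Identifying $Y$ with $X$ by isomorphisms that respect larger and larger finite partitions of $X$, we see that $\alpha\in\overline U$. So an action that lies on none of the countably many boundaries $\overline U\setminus U$ is e.c., and such actions are comeager. In particular, the free actions are dense.

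For fixed $\mcP$, $F$ and $\epsilon$, the set of actions that admit a coupling as in Definition~\ref{d:wc} is open. Countably many triples suffice to test weak compactness, so it remains to see that this set meets every neighborhood of a given free action $\alpha$. After refining $\mcP$, enlarging $F$ and decreasing $\epsilon$, we may assume that the neighborhood consists of the actions for which the law of $(\mcP(x),\mcP(\gamma x))$ is within $\epsilon$ of that for $\alpha$, for all $\gamma\in F$.

Take $V_n$, $\sigma_n$ and $\xi_n$ for $\alpha$ as above, and orient the edges of a treeing of $\alpha$. Label each oriented edge $(x,\gamma x)$ by $\sigma_n(\gamma)$. Multiplying labels and their inverses along paths gives a cocycle $c_n\colon\Gamma\times X\to\Sym(V_n)$. The path from $x$ to $\gamma x$ spells a word, independent of $n$, that equals $\gamma$ in $\Gamma$. Hence $d(c_n(\gamma,x),\sigma_n(\gamma))\to0$ for all $\gamma$ and $x$. So, for the skew product action $\beta_n$ on $X\times V_n$,
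\begin{equation}\label{eq:skew}
d\big(\beta_n(\gamma),\alpha(\gamma)\times\sigma_n(\gamma)\big)\to0.
\end{equation}

Let $\lambda_n$ be the normalized product measure on the pairs of points of $X\times V_n$ that have the same second coordinate. It is invariant under $\alpha(\gamma)\times\sigma_n(\gamma)$, so it is asymptotically $\beta_n$-invariant by (\ref{eq:skew}). It is carried by pairs with the same value of $\xi_n$. Identify $X\times V_n$ with $X$ in such a way that the partitions defined by $\xi_n$ converge to $\mcP$. For large $n$, the action $\beta_n$ then lies in the given neighborhood, again by (\ref{eq:skew}), and $\lambda_n$ satisfies (\ref{eq:wc}).
\end{proof}

\begin{theorem}\label{t:classification}
For each $c\in[1,\infty]$ there is, up to isomorphism, exactly one ergodic, treeable, e.c.\ and weakly compact relation $\mcR_c$ of cost $c$.
\end{theorem}
\begin{proof}
For existence when $c$ is an integer or $\infty$, apply Proposition~\ref{p:generic} to $\mbF_c$. Every $c\in(1,\infty)$ is obtained by restricting or amplifying the relation of cost $2$, by Fact~\ref{f:cost}(1) and Lemma~\ref{l:invariance}(2).

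For uniqueness, let $R$ and $R'$ be two such relations of cost $c$. If $c=1$, they are hyperfinite and Dye's theorem applies. If $1<c<\infty$, choose an integer $k\geq c$ and a set $A$ of measure $(c-1)/(k-1)$. By Fact~\ref{f:cost}, both $R|_A$ and $R'|_A$ are generated by free ergodic actions of $\mbF_k$. These are e.c.\ and weakly compact by Lemma~\ref{l:invariance}, so $R|_A\cong R'|_A$ by Theorem~\ref{t:dye}. An ergodic relation is determined by its restriction to a set of given positive measure. Hence $R\cong R'$.

Suppose $c=\infty$, and let $(a_i)_{i\geq1}$ be a free action of $\mbF_\infty$ generating $R$. We may assume that $a_1$ is ergodic. To see this, let $S$ be generated by the $a_i$ with $i\geq2$. If $u$ is in the full group generated by $a_2,\dots,a_m$ for some $m$, then $(a_1u,a_2,a_3,\dots)$ is a free action, by Gaboriau's results applied to its long initial segments. Such $u$ are dense in $[S]$, and freeness passes to $d$-limits. So the action is free for every $u\in[S]$, and Lemma~\ref{l:ergodic} applies.

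Let $R_m$ be generated by $a_1,\dots,a_m$. It is ergodic and weakly compact. It is also e.c., because the restriction of an e.c.\ action of $\mbF_\infty$ to $\mbF_m$ is e.c.\ \cite[\textsection 3]{BHI}. Define $a_i'$ and $R'_m$ in the same way. For $m\geq2$ we construct tuples $\alpha_m\in\Gen(R_m)$ and $\alpha'_m\in\Gen(R'_m)$, a finite quotient $V_m$ of $\mbF_m$, and maps $\varphi_m,\varphi'_m\colon X\to V_m$ that are equivariant for $\alpha_m$ and $\alpha_m'$, respectively. We start with the given generators and with $V_2$ trivial.

Given the data at stage $m$, regard $V_m$ as a quotient of $\mbF_{m+1}$ in which $s_{m+1}$ is trivial. By Fact~\ref{f:basic}(2) there is $u\in[R_m]$ such that $a_{m+1}u$ preserves the fibers of $\varphi_m$. Then $(\alpha_m,a_{m+1}u)$ lies in $\Gen(R_{m+1})$ and makes $\varphi_m$ equivariant. Do the same for $R'$. Now apply Proposition~\ref{p:tower} on one of the two sides, obtaining $V_{m+1}\to V_m$, and Lemma~\ref{l:lift} on the other. This gives lifts $\varphi_{m+1}$ and $\varphi'_{m+1}$ whose defects are as small as we like. Proposition~\ref{p:correction} then gives $\alpha_{m+1}$ and $\alpha'_{m+1}$, whose first $m$ coordinates are as close as we like to $\alpha_m$ and $\alpha'_m$.

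By alternating sides, we ensure that both $(\varphi_m)$ and $(\varphi'_m)$ generate the measure algebra. By taking the changes small enough, we ensure that the tuples $\alpha_m$ converge coordinatewise to a sequence $\beta$ in $[R]$ whose first $m$ coordinates satisfy the open conditions (\ref{eq:generation}), for $t=a_1,\dots,a_m$ and $\epsilon=1/m$. Then $\beta$ generates $R$. In the same way we get $\beta'$ generating $R'$. Both $\beta$ and $\beta'$ are conjugate to the action of $\mbF_\infty$ on $\varprojlim V_m$, so $R\cong R'$.
\end{proof}

\begin{cor}\label{c:treeable}
Let $\Gamma$ be an infinite strongly treeable group of cost $c$. The actions whose orbit relation is isomorphic to $\mcR_c$ are comeager in $A(\Gamma)$.
\end{cor}
\begin{proof}
Combine Proposition~\ref{p:generic}, Lemma~\ref{l:invariance}, Fact~\ref{f:cost}(3) and Theorem~\ref{t:classification}.
\end{proof}

The classification also applies to concrete actions.

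\begin{cor}\label{c:surface}
Let $\Sigma_g$ be the fundamental group of the closed orientable surface of genus $g\geq2$. The actions $\Sigma_g\actson\widehat\Sigma_g$ and $\mbF_{2g-1}\actson\widehat\mbF_{2g-1}$ are orbit equivalent.
\end{cor}
\begin{proof}
The first action is free, ergodic and profinite, hence weakly compact. It is treeable by \cite{CGMT}, and has cost $2g-1$ by \cite{Ga}. The group $\Sigma_g$ has Kechris's property MD \cite{BTD}, and so also property EMD, since it is not a Kazhdan group \cite{TD}. By \cite{GSTD}, the action of a group with EMD on its profinite completion is e.c. Thus both actions generate $\mcR_{2g-1}$.
\end{proof}

\begin{rem}
The restriction of $\mcR_c$ to a set of measure $r>0$ is $\mcR_{1+(c-1)/r}$. In particular, the relation generated by a generic action of $\mbF_\infty$ is isomorphic to each of its restrictions, so its fundamental group consists of all positive reals.
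\end{rem}

\noindent\hrulefill

\section{Existentially closed actions that are not generic}\label{s:many}

We end by showing that weak compactness is far from automatic for e.c.\ actions. We first need e.c.\ extensions that preserve ergodicity. A \emph{finite extension} of $X$ is an extension of the form $X\times\{1,\dots,m\}\to X$, with the uniform measure on the fibers.

\begin{prop}\label{p:closure}
Let $k<\omega$. Every free ergodic action of $\mbF_k$ has an ergodic e.c.\ extension that is the inverse limit of a sequence of successive finite extensions.
\end{prop}
\begin{proof}
We claim that if $\mbF_k\actson X$ is free and ergodic, then any condition satisfied in an extension $Y$ is satisfied in an ergodic finite extension. After multiplying $Y$ by an atomless space with the trivial action, we may assume that $Y=X\times[0,1)$ is a skew product, given by maps $c_i\colon X\to\Aut([0,1))$. Approximate the $c_i$ in measure by maps into some $H_n$, and the witness $\xi$ by a function that depends only on $x$ and on the interval of length $1/n!$ containing the second coordinate. Since conditions are open, we get a finite extension $Y'$ that satisfies ours.

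Let $S$ be the relation on $Y'$ whose classes are the fibers, and let $t$ be the first generator of the action on $Y'$. Each $tu$ with $u\in[S]$ lifts $a_1$, and so is aperiodic. By Lemma~\ref{l:ergodic}, an arbitrarily small change of this form makes every invariant set a union of fibers. The extension is then ergodic and still satisfies the condition. This proves the claim.

Now build ergodic finite extensions $X=X_0\leftarrow X_1\leftarrow\cdots$. Arrange that, for each $n$, each of the countably many test conditions over $X_n$ is considered at some stage $m\geq n$, and is satisfied in $X_{m+1}$ if it is satisfied in any extension of $X_m$. The inverse limit is ergodic and e.c.
\end{proof}

As a first application, all weakly compact free ergodic actions of a free group come from a single profinite one.

\begin{cor}
Let $2\leq k<\omega$. A free ergodic action of $\mbF_k$ is weakly compact if and only if it is a factor of an action that is orbit equivalent to $\wFk$.
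\end{cor}
\begin{proof}
Weak compactness passes to factors, by pushing couplings forward, and to inverse limits, by pulling densities back. It also passes to finite extensions: take the product of $\lambda$ with the uniform measure on the diagonal of $\{1,\dots,m\}^2$, where $\lambda$ satisfies (\ref{eq:wc}) for a partition on whose atoms the cocycle of each generator is constant. Now apply Proposition~\ref{p:closure} and Theorem~\ref{t:dye}.
\end{proof}

\begin{example}
A non-trivial Bernoulli shift $X$ of $\mbF_2$ is not weakly compact. Indeed, $X\times X$ has spectral gap, so an almost invariant, absolutely continuous coupling is close to the product measure. Hence no e.c.\ extension of $X$ is approximately isomorphic to $\wFk$. This already answers \cite[Question~1.6]{BHI}.
\end{example}

To get continuum many examples, we combine property (T) with a separability argument, in the tradition of \cite{Hj05,GP,Io11,Ep}. Aaserud and Popa \cite{AP} had already used property (T) to study approximate isomorphism.

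Let $\Lambda=\SL_3(\mbZ)$, which is a $2$-generated Kazhdan group, and fix a surjection $\mbF_2\to\Lambda$. Take a family $(\pi_j)_{j\in J}$ of continuum many inequivalent infinite-dimensional irreducible unitary representations of $\Lambda$ (see \cite{Hj05,Ke}). Let $Y_j$ be the Gaussian action associated with the realification of $\pi_j$, regarded also as an action of $\mbF_2$. It is ergodic, and its complexified first chaos contains a copy of $\pi_j$. Fix a unit vector $f_j$ in this copy. Its real and imaginary parts are centered Gaussian, so $\|f_j\|_4\leq2$.

\begin{lem}\label{l:separated}
There is $\kappa>0$ with the following property. If $j\neq l$, and $\beta,\beta'\in G^2$ have factor maps $\rho\colon X\to Y_j$ and $\rho'\colon X\to Y_l$ respectively, then
$$d(\beta,\beta')+\|f_j\circ\rho-f_l\circ\rho'\|_2\geq\kappa.$$
\end{lem}
\begin{proof}
Suppose the sum is less than $\kappa$, and let $\lambda=(\rho,\rho')_*\mu$, a coupling on $Y_j\times Y_l$. For $i=1,2$ we have $s_i\lambda=(\rho b_i,\rho'b_i')_*\mu$ and $\lambda=(\rho b_i,\rho'b_i)_*\mu$, so $\|s_i\lambda-\lambda\|<\kappa$. Also, $\lambda\{|f_j-f_l|>1\}<\kappa^2$.

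Let $\nu$ be a convex combination, with positive coefficients, of all the $\Lambda$-translates of $\lambda$. In the unitary representation of $\Lambda$ on $L^2(\nu)$, the unit vector $(d\lambda/d\nu)^{1/2}$ is moved by at most $\sqrt{2\kappa}$ by the generators. By property (T), it is close to an invariant unit vector $\zeta$. The measure $\lambda'=|\zeta|^2\nu$ is $\Lambda$-invariant, and its marginals are absolutely continuous. By ergodicity, it is a joining of $Y_j$ and $Y_l$. It is close to $\lambda$ in total variation, so $\lambda'\{|f_j-f_l|>1\}\leq\epsilon$, where $\epsilon$ depends only on $\kappa$ and tends to $0$ with it. By the Cauchy--Schwarz inequality,
$$\int|f_j-f_l|^2\,d\lambda'\leq1+16\sqrt\epsilon.$$
But $f_j$ and $f_l$ generate inequivalent irreducible subrepresentations of $L^2(\lambda')$, so they are orthogonal and the integral equals $2$. This is impossible for small $\kappa$.
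\end{proof}

\begin{theorem}\label{t:many}
Let $\Gamma$ be a countable non-amenable group. There are continuum many e.c.\ actions of $\Gamma$ on $X$, no two of which are approximately isomorphic or orbit equivalent. If $\Gamma=\mbF_k$ with $2\leq k<\omega$, they can be taken ergodic.
\end{theorem}
\begin{proof}
By the theorem of Gaboriau--Lyons \cite{GL} and Epstein's co-induction construction \cite{Ep} (see also \cite[\textsection 3]{IKT}), for every action $Y$ of $\mbF_2$ there is a free action of $\Gamma$ whose full group contains an action of $\mbF_2$ that has $Y$ as a factor. Apply this to $Y_j$, and pass to an e.c.\ extension $\alpha_j$. The full group of $\alpha_j$ still contains a pair $\beta_j$ with a factor map $\rho_j$ onto $Y_j$. If $\Gamma=\mbF_k$, we instead let the extra generators act trivially on $Y_j$, multiply by a Bernoulli shift, and apply Proposition~\ref{p:closure}. Then $\alpha_j$ is ergodic, and we take for $\beta_j$ its first two generators.

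Fix $\alpha\in A(\Gamma)$. We claim that only countably many $\alpha_j$ are approximately isomorphic or orbit equivalent to $\alpha$. Let $M$ be the set of maps $X\to X$ that send each point into its own $\alpha$-orbit; it is separable for $d$. For each such $j$ we can conjugate $\alpha_j$, together with $\beta_j$ and $\rho_j$, so that $\beta_j$ is within $\kappa/4$ of $M^2$. This is clear in the case of orbit equivalence. In the other case it holds because, outside a small set, $\beta_j$ is pieced together from finitely many elements of $\Gamma$. If there were uncountably many such $j$, the separability of $M^2\times L^2(X)$ would give $j\neq l$ with
$$d(\beta_j,\beta_l)<3\kappa/4\quad\text{and}\quad\|f_j\circ\rho_j-f_l\circ\rho_l\|_2<\kappa/4,$$
contrary to Lemma~\ref{l:separated}.

Join $j,l\in J$ when $\alpha_j$ and $\alpha_l$ are approximately isomorphic or orbit equivalent. By the claim, the connected components of this graph are countable. Choose one index from each.
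\end{proof}

\begin{rem}
For an amenable group, any two free actions on $X$ are approximately isomorphic, by the Ornstein--Weiss lemma (see \cite{AP}). Thus a countable group is amenable if and only if its separable e.c.\ actions are all approximately isomorphic.
\end{rem}

\noindent\hrulefill

\begin{thebibliography}{CGMT21}

\bibitem[AP18]{AP} A.~N. Aaserud and S.~Popa, \emph{Approximate equivalence of group actions}, Ergodic Theory Dynam. Systems \textbf{38} (2018).

\bibitem[AS90]{AS} S.~Adams and R.~Spatzier, \emph{Kazhdan groups, cocycles and trees}, Amer. J. Math. \textbf{112} (1990).

\bibitem[BBM13]{BBM} I.~Ben~Yaacov, A.~Berenstein, and J.~Melleray, \emph{Polish topometric groups}, Trans. Amer. Math. Soc. \textbf{365} (2013).

\bibitem[BHI24]{BHI} A.~Berenstein, C.~W. Henson, and T.~Ibarluc\'ia, \emph{Existentially closed measure-preserving actions of free groups}, Fund. Math. \textbf{264} (2024).

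\bibitem[Bow15]{Bo} L.~Bowen, \emph{Weak density of orbit equivalence classes of free group actions}, Groups Geom. Dyn. \textbf{9} (2015).

\bibitem[BTD13]{BTD} L.~Bowen and R.~Tucker-Drob, \emph{On a co-induction question of Kechris}, Israel J. Math. \textbf{194} (2013).

\bibitem[CGMT21]{CGMT} C.~Conley, D.~Gaboriau, A.~Marks, and R.~Tucker-Drob, \emph{One-ended spanning subforests and treeability of groups}, arXiv:2104.07431.

\bibitem[Dye59]{Dye} H.~A. Dye, \emph{On groups of measure preserving transformations. I}, Amer. J. Math. \textbf{81} (1959).

\bibitem[EL10]{EL} G.~Elek and G.~Lippner, \emph{Sofic equivalence relations}, J. Funct. Anal. \textbf{258} (2010).

\bibitem[Eps07]{Ep} I.~Epstein, \emph{Orbit inequivalent actions of non-amenable groups}, arXiv:0707.4215.

\bibitem[Gab00]{Ga} D.~Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}, Invent. Math. \textbf{139} (2000).

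\bibitem[GL09]{GL} D.~Gaboriau and R.~Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. \textbf{177} (2009).

\bibitem[GP05]{GP} D.~Gaboriau and S.~Popa, \emph{An uncountable family of nonorbit equivalent actions of $\mbF_n$}, J. Amer. Math. Soc. \textbf{18} (2005).

\bibitem[GSTD25]{GSTD} I.~Goldbring, B.~Seward, and R.~Tucker-Drob, \emph{Existentially closed measure-preserving actions of approximately treeable groups}, arXiv:2507.03195.

\bibitem[Hjo05]{Hj05} G.~Hjorth, \emph{A converse to Dye's theorem}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem[Hjo06]{Hj06} G.~Hjorth, \emph{A lemma for cost attained}, Ann. Pure Appl. Logic \textbf{143} (2006).

\bibitem[IKT09]{IKT} A.~Ioana, A.~S. Kechris, and T.~Tsankov, \emph{Subequivalence relations and positive-definite functions}, Groups Geom. Dyn. \textbf{3} (2009).

\bibitem[Ioa11]{Io11} A.~Ioana, \emph{Orbit inequivalent actions for groups containing a copy of $\mbF_2$}, Invent. Math. \textbf{185} (2011).

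\bibitem[Ioa16]{Io16} A.~Ioana, \emph{Orbit equivalence and Borel reducibility rigidity for profinite actions with spectral gap}, J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem[Kec10]{Ke} A.~S. Kechris, \emph{Global aspects of ergodic group actions}, Math. Surveys Monogr., vol.~160, Amer. Math. Soc., 2010.

\bibitem[KM04]{KM} A.~S. Kechris and B.~D. Miller, \emph{Topics in orbit equivalence}, Lecture Notes in Math., vol.~1852, Springer, 2004.

\bibitem[KST99]{KST} A.~S. Kechris, S.~Solecki, and S.~Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. \textbf{141} (1999).

\bibitem[MT17]{MT} B.~D. Miller and A.~Tserunyan, \emph{Edge sliding and ergodic hyperfinite decomposition}, preprint, 2017.

\bibitem[OP10]{OP} N.~Ozawa and S.~Popa, \emph{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. of Math. (2) \textbf{172} (2010).

\bibitem[OW80]{OW} D.~S. Ornstein and B.~Weiss, \emph{Ergodic theory of amenable group actions. I. The Rohlin lemma}, Bull. Amer. Math. Soc. (N.S.) \textbf{2} (1980).

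\bibitem[TD15]{TD} R.~Tucker-Drob, \emph{Weak equivalence and non-classifiability of measure preserving actions}, Ergodic Theory Dynam. Systems \textbf{35} (2015).

\end{thebibliography}

\end{document}
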